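\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\iso}{\cong}
\newcommand{\PSL}{\mathit{PSL}}

\begin{document}
\title[Suspended vanishing cycles]{Suspended vanishing cycles, \\ with an application to Donaldson's question}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a nodal degeneration we mean a proper flat holomorphic map from a K\"ahler space onto a disc, whose fibres $X_t$, $t \neq 0$, are smooth, and whose central fibre $X_0$ is singular with only ordinary double points. Each double point determines a Lagrangian sphere in $X_t$, its vanishing cycle. Donaldson \cite{donaldson} asked whether every Lagrangian sphere in a smooth complex projective variety arises in this way. We show that this fails in each dimension $n \geq 2$, even if one is allowed to move the sphere by a symplectomorphism and to change the complex structure arbitrarily.

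\begin{theorem} \label{th:main}
For every $n \geq 2$ there is a smooth complex projective variety $X$ of dimension $n$, with ample canonical bundle and a K\"ahler form in the canonical class, such that:
\begin{itemize}
\item[(i)] $X$ contains an embedded Lagrangian sphere.
\item[(ii)] Every compact K\"ahler manifold homotopy equivalent to $X$ is biholomorphic to $X$ or to its complex conjugate.
\item[(iii)] No nodal degeneration has smooth fibres homotopy equivalent to $X$.
\end{itemize}
\end{theorem}

The closest earlier result is that of Corti and Smith \cite{corti-smith}. They used Mori theory to find a nullhomologous Lagrangian sphere in a projective threefold which is not a vanishing cycle. For surfaces the question has, to our knowledge, remained open, and the available evidence pointed the other way (see \cite{hind,evans} for some rational surfaces, and \cite{sheridan-smith} for a Floer-theoretic statement about certain $K3$ surfaces).

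The idea comes from Seidel's study of the suspension of a Lefschetz fibration, which adds the square of a new variable to a function $p$. In \cite[Section 6]{seidel}, a vanishing cycle of the suspension is identified with the double of a Lefschetz thimble of $p$, and this is used to compute Fukaya categories. The description as a double involves only one fibre of the suspension, and says exactly where in that fibre the sphere lies. We use it to see that the sphere embeds into a quotient of the fibre, by a group which preserves no other fibre. In the quotient the sphere is still present, but the degeneration is lost. Two further ingredients are borrowed. A finite cover of $X$ is a variety of the kind introduced by Dimca, Papadima and Suciu \cite{dps}. The use of triangle groups to obtain a rigid quotient follows Beauville's surfaces, as analyzed by Catanese \cite{catanese00}.

The sphere in (i) can be replaced by the Milnor fibre of any isolated hypersurface singularity (Theorem \ref{th:milnor}), so $X$ can be made to contain infinitely many non-isotopic Lagrangian spheres. All these varieties have infinite fundamental group. We also give a simply connected surface for which the answer to Donaldson's question is negative (Proposition \ref{th:quadric}), but that surface does not have properties (ii) and (iii).

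\section{Suspension\label{sec:suspension}}

Let $P$ be a K\"ahler manifold of complex dimension $n$, and $p: P \rightarrow \C$ a holomorphic function having $1$ as a regular value. A {\em thimble} for $p$ is a Lagrangian submanifold $U \subset P$, parametrized by the closed unit ball $\{|t| \leq 1\} \subset \R^n$ in such a way that
\begin{equation}
p|U = |t|^2.
\end{equation}
Its boundary $V = \partial U$ is a Lagrangian sphere in $p^{-1}(1)$. This agrees with the usual terminology: the centre of $U$ is a nondegenerate critical point, and $V$ is its vanishing cycle along the path $[0,1]$.

Take another such datum in dimension one, consisting of a Riemann surface $\Sigma$ with an area form, a function $\phi$, and a thimble $I \iso [-1,1]$. Define the suspension by
\begin{equation}
\begin{aligned}
& p^\sigma(x,y) = p(x) + \phi(y): P \times \Sigma \longrightarrow \C, \\
& U^\sigma = \{(x,y) \in U \times I \;:\; p^\sigma(x,y) \leq 1\}.
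\end{aligned}
\end{equation}
Up to a sign, the construction from \cite{seidel} is the case $\Sigma = \C$, $\phi(y) = y^2$. The product $U \times I$ is Lagrangian, and if $s$ is the parameter on $I$, the restriction of $p^\sigma$ to it equals $|t|^2 + s^2$. This proves:

\begin{lemma} \label{th:double}
Suppose that $1$ is a regular value of $p^\sigma$. Then $U^\sigma$ is a thimble for $p^\sigma$. Its boundary $V^\sigma$ lies in $U \times I$, and projection to $P$ exhibits $V^\sigma$ as two copies of $U$ glued along $V$. \qed
\end{lemma}

\section{A double cover\label{sec:quadric}}

The following example shows, in a simple situation, how a symmetry restricts the possible vanishing cycles. Nothing later depends on it.

Let $Q \subset \C P^3$ be a smooth quadric, and $W \rightarrow Q$ the double cover branched along a smooth curve in $|\mathcal{O}(6)|$, with covering involution $\iota$. The surface $W$ is simply connected. Its canonical bundle is the pullback of $\mathcal{O}(1)$, and $K^2 = p_g = 4$. Equip $W$ with a K\"ahler form in the canonical class. Call $\delta \in H_2(W;\Z)$ a {\em vanishing class} if it is obtained from a vanishing cycle of some nodal degeneration by transport through smooth families, where all the surfaces involved, including the nodal one, have ample canonical bundle. Every vanishing class is represented by a Lagrangian sphere.

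The ampleness condition excludes no vanishing cycles. Indeed, in the families used for symplectic parallel transport the K\"ahler class is locally constant, so it stays equal to the canonical class on smooth fibres. The same then holds on a nodal fibre, whose second cohomology injects into that of a nearby fibre.

\begin{proposition} \label{th:quadric}
$W$ contains a Lagrangian sphere whose homology class is not a vanishing class.
\end{proposition}

\begin{proof}
By \cite{horikawa}, the canonical system of a minimal surface of general type with $K^2 = p_g = 4$ is base point free, and defines a map of degree two onto a quadric. For each of the families above, the relative canonical map is therefore finite of degree two. Since the total space is normal, $\iota$ extends to a fibrewise involution of it. That involution either fixes a given node or takes it to another node. Hence, every vanishing class satisfies
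\begin{equation} \label{eq:constraint}
\delta \cdot \iota\delta \in \{-2,0,2\}.
\end{equation}

Let $\VV$ be the set of vanishing classes obtained by keeping $Q$ fixed and letting the branch curve acquire a node. Locally, the corresponding spheres are suspensions, and $\iota$ exchanges their two halves. So $\VV$ lies in the $(-1)$-eigenspace $H^- \subset H_2(W;\R)$. Let $G$ be the monodromy group on $H^-$ of the family $\{z^2 = f(x)\}$, where $f \in H^0(Q,\mathcal{O}(6))$ lies outside the discriminant. It is generated by the reflections in $\VV$, and acts transitively on $\VV$ because the discriminant is irreducible.

If one allows all $f$, the total space of this family is an affine bundle over the total space of $\mathcal{O}_Q(3)$, so it is smooth and homotopy equivalent to $Q$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{deligne}, monodromy invariant cohomology classes are pulled back from $Q$. Thus no nonzero element of $H^-$ is orthogonal to $\VV$, and $\VV$ spans $H^-$. It follows that $H^-$ is irreducible, since a nonzero invariant subspace must contain an element of $\VV$. The intersection form on $H^-$ is indefinite: it is negative on $\VV$, and positive on the duals of real parts of holomorphic two-forms. An irreducible real representation of a finite group has no indefinite invariant symmetric form, so $G$ is infinite. By irreducibility, every nonzero vector has an infinite orbit.

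Now degenerate $Q$ to a cone whose vertex is not on the branch curve. The double cover acquires two nodes exchanged by $\iota$, which gives a Lagrangian sphere $S \subset W$ with $[S] \cdot \iota[S] = 0$. The integral class $[S] - \iota[S] \in H^-$ is nonzero, so its orbit is unbounded, and therefore its intersection numbers with elements of $\VV$ are unbounded. Choose a Lagrangian sphere $V$ with $[V] \in \VV$, such that $k = [V] \cdot [S] = -[V] \cdot \iota[S]$ satisfies $|k| \geq 2$. Let $L$ be the image of $V$ under the Dehn twist along $S$. Then
\begin{equation}
[L] \cdot \iota[L] = ([V] + k[S]) \cdot (-[V] + k\,\iota[S]) = 2 - 2k^2 \leq -6,
\end{equation}
which violates \eqref{eq:constraint}.
\end{proof}

Here $L$ is still the image of a vanishing cycle under a symplectomorphism. To rule that out as well, we need a much larger symmetry group.

\section{Triangle maps\label{sec:triangle}}

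Set $\zeta = e^{2\pi i/3}$ and $\Lambda = (1-\zeta)\Z[\zeta] \subset \C$. Note that $1 \notin \Lambda$. Let $\Theta$ be the solvable group of transformations $z \mapsto \rho z + b$ with $\rho^3 = 1$ and $b \in \Lambda$. It is the orientation-preserving part of the group generated by reflections in the sides of the equilateral triangle with vertices $0$, $1$, $1+\zeta$.

Fix an integer $a \geq 2$; for Theorem \ref{th:main}, $a = 2$ is enough. In the hyperbolic plane $\HH$, take a triangle $T$ with counterclockwise vertices $o,o',o''$ and angles $\pi/3a$, $\pi/3$, $\pi/3$. Let $\Delta$ be the orientation-preserving part of its reflection group. Map $T$ conformally onto the equilateral triangle, sending $o,o',o''$ to $0,1,1+\zeta$. By Schwarz reflection, this extends to a holomorphic function $\phi: \HH \rightarrow \C$ satisfying
\begin{equation} \label{eq:equivariance}
\phi(\gamma x) = \rho(\gamma)\phi(x) + b(\gamma), \quad \gamma \in \Delta,
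\end{equation}
where $(\rho,b): \Delta \rightarrow \Theta$ is a surjective homomorphism. The critical points of $\phi$ form the orbit $\Delta o$. Near each of them, $\phi = \lambda + u^a$ for some local coordinate $u$ and some $\lambda \in \Lambda$. Consider
\begin{equation}
p_n(x_0,\dots,x_n) = \phi(x_0) + \cdots + \phi(x_n): \HH^{n+1} \longrightarrow \C.
\end{equation}
All critical values of $p_n$ lie in $\Lambda$, so $\tilde{X}_n = p_n^{-1}(1)$ is a complex manifold of dimension $n$. We give it the K\"ahler form $\omega$ obtained by restricting the sum of the hyperbolic area forms, divided by $2\pi$.

Suppose for the moment that $a = 2$. The half-turn $r$ about $o$ belongs to $\Delta$, and has trivial image in $\Theta$. Let $I$ be the geodesic segment $[o,o'] \cup r[o,o']$. On it, $\phi$ is real, has a nondegenerate minimum at $o$ and no other critical point, and equals $1$ at both ends. So $I$ is a thimble for $\phi$, with parameter $t = \pm\sqrt{\phi}$, and $p_n$ is the $n$-fold suspension of $p_0 = \phi$. Lemma \ref{th:double} yields a Lagrangian sphere
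\begin{equation} \label{eq:sphere}
V_n = \{x \in I^{n+1} \;:\; t_0^2 + \cdots + t_n^2 = 1\} \subset \tilde{X}_n.
\end{equation}

\begin{lemma} \label{th:segment}
Let $a = 2$, and suppose that $\gamma \in \Delta$ takes $x \in I$ to a point of $I$. If $x$ is not an endpoint of $I$, or if $\rho(\gamma) = 1$, then $\gamma$ fixes $o$, and in particular has finite order.
\end{lemma}

\begin{proof}
Multiplying $\gamma$ by $r$ on either side affects neither the assumptions nor the conclusion. We may therefore suppose that $x$ and $\gamma x$ lie on $[o,o']$. Distinct points of $T$ lie in distinct orbits, so $\gamma x = x$. If $x = o$, there is nothing to prove. Interior points of $[o,o']$ have trivial stabilizer in $\Delta$. Finally, $\rho$ is injective on the stabilizer of $o'$.
\end{proof}

We return to general $a$. Suppose that $\Pi \subset \Delta$ is a torsion-free subgroup of finite index, such that
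\begin{equation} \label{eq:pi}
\rho(\Pi) = 1, \quad b(\Pi) = \Lambda.
\end{equation}
Define
\begin{equation}
K_n = \{\gamma \in \Pi^{n+1} \;:\; b(\gamma_0) + \cdots + b(\gamma_n) = 0\}, \quad Y_n = \tilde{X}_n/K_n.
\end{equation}
The next statement is essentially contained in \cite{dps}, and we recall the argument.

\begin{lemma} \label{th:dps}
For $n \geq 1$, $Y_n$ is a connected smooth projective variety whose canonical class is represented by $\omega$, and $K_n$ is finitely generated. For $n \geq 2$, $\tilde{X}_n$ is connected and simply connected.
\end{lemma}

\begin{proof}
Write $C = \HH/\Pi$ and $E = \C/\Lambda$. By \eqref{eq:equivariance}, $p_n$ descends to a map
\begin{equation} \label{eq:compact}
\bar{p}_n: C^{n+1} \longrightarrow E.
\end{equation}
The group $\Pi^{n+1}$ permutes the level sets $p_n^{-1}(1+\lambda)$, $\lambda \in \Lambda$, transitively, with stabilizer $K_n$. Hence $Y_n$ is a regular fibre of \eqref{eq:compact}. Its normal bundle is trivial, so its canonical bundle is the restriction of that of $C^{n+1}$.

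We have $\HH^{n+1}/K_n = C^{n+1} \times_E \C$. On this space, $p_n$ is a proper holomorphic function with isolated critical points. By Picard-Lefschetz theory, applied over an exhausting sequence of discs, the space is obtained up to homotopy by attaching $(n+1)$-cells to the regular fibre $Y_n$. Therefore $Y_n$ is connected, and $\pi_1(Y_n) \rightarrow K_n$ is onto for $n \geq 1$ and an isomorphism for $n \geq 2$.
\end{proof}

From now on we fix $n \geq 2$, and usually omit it from the notation.

\section{Free quotients\label{sec:quotients}}

Let $\Gamma_0 \subset \Delta^{n+1}$ be the subgroup of those $\gamma$ for which
\begin{equation} \label{eq:gamma0}
\rho(\gamma_0) = \cdots = \rho(\gamma_n), \quad b(\gamma_0) + \cdots + b(\gamma_n) = 1 - \rho(\gamma_0).
\end{equation}
Writing $\rho(\gamma)$ for the common value of the $\rho(\gamma_j)$, we have
\begin{equation} \label{eq:rotate}
p_n(\gamma x) - 1 = \rho(\gamma)\,(p_n(x) - 1).
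\end{equation}
So $\Gamma_0$ preserves $\tilde{X}$, and rotates the other fibres around it. We are looking for a subgroup which acts freely, but still surjects onto each factor $\Delta$.

A {\em matching condition} consists of two indices $i \neq j$, a nonabelian finite simple group $H$, and two surjections $\theta,\theta': \Delta \rightarrow H$. An element $\gamma \in \Gamma_0$ satisfies it if $\theta(\gamma_i) = \theta'(\gamma_j)$.

\begin{theorem}[\protect{Garion-Penegini \cite{garion-penegini}}] \label{th:beauville}
For all sufficiently large $d$, there are two surjections $\theta,\theta'$ from $\Delta$ to the alternating group of degree $d$, with the following property. If $\gamma,\gamma' \in \Delta$ have finite order and $\theta(\gamma) = \theta'(\gamma')$, then $\gamma = \gamma' = 1$.
\end{theorem}

In its original form, this says that for any two hyperbolic types, almost all alternating groups admit an unmixed Beauville structure of those types. We have taken both types to be $(3a,3,3)$, and used the fact that every element of finite order in $\Delta$ is conjugate to a rotation about a vertex of $T$.

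Call $\Gamma \subset \Gamma_0$ {\em admissible} if it is the subgroup defined by a finite list of matching conditions, such that the groups $H$ in the list are pairwise non-isomorphic, and such that for each pair $i<j$ the list contains a condition as in Theorem \ref{th:beauville}. Admissible subgroups exist, since we can use a different $d$ for each pair. By construction,
\begin{equation} \label{eq:two}
\parbox{28em}{if two of the components of $\gamma \in \Gamma$ have finite order, then both of them are trivial.}
\end{equation}

\begin{lemma} \label{th:admissible}
Let $\Gamma$ be admissible. Then $\Gamma$ acts freely on $\HH^{n+1}$, and each projection $\Gamma \rightarrow \Delta$ is onto. Moreover, there is a torsion-free normal subgroup $\Pi \subset \Delta$ of finite index, satisfying \eqref{eq:pi}, such that $\Gamma \cap \Pi^{n+1} = K_n$.
\end{lemma}

\begin{proof}
If $\gamma$ has a fixed point, all its components have finite order, so $\gamma = 1$ by \eqref{eq:two}.

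Let $N \subset \Delta$ be the intersection of the kernels of all the $\theta$ and $\theta'$ in the list. It is normal, of finite index, and torsion-free. The quotient $\Delta/N$ is a subdirect product of nonabelian simple groups, hence a product of such groups, and in particular perfect. The quotient of $\Theta$ by the image of $N$ is then both perfect and solvable. Therefore, $N \rightarrow \Theta$ is onto. It follows that $\Pi = N \cap \ker(\rho)$ satisfies \eqref{eq:pi}. Elements of $\Pi^{n+1}$ satisfy all the matching conditions, so $\Gamma \cap \Pi^{n+1} = K_n$.

For a fixed index $i$, consider the homomorphism
\begin{equation} \label{eq:independent}
\Delta \longrightarrow \Theta \times \textstyle\prod H,
\end{equation}
where the product is over the conditions involving $i$, and we use whichever of $\theta,\theta'$ is applied to the $i$-th component. It surjects onto $\prod H$ because the factors are simple and pairwise non-isomorphic. Since $N \rightarrow \Theta$ is onto, \eqref{eq:independent} is itself surjective. Now suppose that one component $\gamma_j$ is given. Choose elements of $\Theta$ for the other indices so that \eqref{eq:gamma0} holds. Also choose an element of $H$ for each condition, taking it to be the image of $\gamma_j$ if the condition involves $j$. By surjectivity of \eqref{eq:independent}, there are $\gamma_i$, $i \neq j$, with these prescribed images. Together with $\gamma_j$, they form an element of $\Gamma$.
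\end{proof}

In particular, $K = K_n$ is a normal subgroup of finite index in $\Gamma$. By Lemma \ref{th:dps},
\begin{equation} \label{eq:x}
X = \tilde{X}/\Gamma
\end{equation}
is a free finite quotient of $Y$. It is therefore a smooth projective variety with $\pi_1(X) = \Gamma$, and its canonical class is represented by the K\"ahler form $\omega$.

\begin{proposition} \label{th:embeds}
Let $a = 2$, and let $\Gamma$ be admissible. Then the Lagrangian sphere \eqref{eq:sphere} embeds into $X$.
\end{proposition}

\begin{proof}
Suppose that $x$ and $\gamma x$ both lie on $V_n$, for some $\gamma \in \Gamma$. Then $x_j$ and $\gamma_jx_j$ lie in $I$ for all $j$. Since $\sum_j t_j^2 = 1$, at most one of the $x_j$ is an endpoint of $I$. By Lemma \ref{th:segment}, at least $n \geq 2$ components of $\gamma$ have finite order, and by \eqref{eq:two} these are trivial. Hence $\rho(\gamma) = 1$. Lemma \ref{th:segment} now shows that every component has finite order, so $\gamma = 1$.
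\end{proof}

\section{Milnor fibres\label{sec:milnor}}

By imposing more matching conditions, one can embed larger parts of $\tilde{X}$. We need a standard fact about Fuchsian groups (compare \cite{long-reid}).

\begin{lemma} \label{th:residual}
For any $1 \neq \gamma \in \Delta$, there are arbitrarily large primes $\ell$ and surjections $\theta: \Delta \rightarrow \PSL_2(\F_\ell)$ with $\theta(\gamma) \neq 1$.
\end{lemma}

\begin{proof}
After conjugation, $\Delta$ is generated by finitely many matrices of determinant one with entries in a number field. For all but finitely many primes $\ell$ which split completely in that field, reduction gives a homomorphism to $\PSL_2(\F_\ell)$. Any given nontrivial element survives for large $\ell$. Since $\Delta$ is infinite and not solvable, the image for large $\ell$ has more than $60$ elements and is not metabelian. By Dickson's classification, no proper subgroup has these properties.
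\end{proof}

\begin{lemma} \label{th:compact}
For every compact $B \subset \tilde{X}$, there is an admissible $\Gamma$ such that $B$ injects into $\tilde{X}/\Gamma$.
\end{lemma}

\begin{proof}
Start with any admissible group. Only finitely many of its elements $\gamma \neq 1$ satisfy $\gamma B \cap B \neq \emptyset$, and we remove them one at a time. Choose $i$ with $\gamma_i \neq 1$, and any $j \neq i$. Apply Lemma \ref{th:residual} to $\gamma_i$, with $\PSL_2(\F_\ell)$ larger than all the simple groups used so far. Since $\theta(\gamma_i)$ is not central, we can compose $\theta$ with an inner automorphism to get $\theta'$ such that $\theta'(\gamma_j) \neq \theta(\gamma_i)$. Add this matching condition to the list.
\end{proof}

Let $q$ be a polynomial in $n+1$ variables with $q(0) = 0$, which has an isolated critical point at the origin, of Milnor number $\mu$. Its Milnor fibre $M$ is a simply connected Liouville domain, well-defined up to deformation. Floer cohomology will be taken with $\Z/2$ coefficients.

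\begin{theorem} \label{th:milnor}
Let $a \geq \mu+2$. There is an admissible $\Gamma$ such that $X$ contains a symplectically embedded Milnor fibre $M$ of $q$. For Lagrangian spheres in the interior of $M$, Floer cohomology in $X$ agrees with that in $M$.
\end{theorem}

\begin{proof}
Take any $\Pi$ as in Lemma \ref{th:admissible}. Near one of its critical points, \eqref{eq:compact} has the form $u_0^a + \cdots + u_n^a$. Let $\beta$ be a cutoff function supported in that chart and equal to $1$ near the origin. For small $s \in \C$, consider $\bar{p}_n + s\beta q$. Where this fails to be holomorphic, it is $C^1$-close to a holomorphic submersion. Hence its regular fibres are symplectic, and its critical points lie in the region where it is holomorphic. The pairs $(s,z)$ such that $z$ is a critical value form a proper analytic subset, whose complement is connected. By parallel transport, all regular fibres are symplectomorphic to $Y$. For $s \neq 0$, the critical point at the origin is equivalent to that of $sq$, which is $(\mu+1)$-determined. So $Y$ contains a Milnor fibre $M$ of $q$. Since $M$ is simply connected, it lifts to $\tilde{M} \subset \tilde{X}$. Apply Lemma \ref{th:compact} to $\tilde{M}$.

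The form $\omega$ is exact on $\tilde{X}$. In particular, $X$ contains no nonconstant pseudo-holomorphic spheres, or discs with boundary on a Lagrangian sphere. Because $H^1(M;\R) = 0$, there is a primitive of $\omega$ on $\tilde{X}$ which restricts to the Liouville form on $\tilde{M}$. Take two transverse Lagrangian spheres in $M$, and use almost complex structures on $X$ which are of contact type along $\partial M$. The boundary of a Floer strip is a loop in $M$, so the strip has a lift to $\tilde{X}$ whose boundary lies in $\tilde{M}$. By the integrated maximum principle \cite[Lemma 7.2]{abouzaid-seidel}, the entire lift lies in $\tilde{M}$. The two Floer complexes are therefore the same.
\end{proof}

\begin{corollary}
One can choose $a$ and an admissible $\Gamma$ so that $X$ contains infinitely many Lagrangian spheres, no two of which are Lagrangian isotopic.
\end{corollary}

\begin{proof}
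Take $q = u_0^3 + u_1^2 + \cdots + u_n^2$. By \cite{khovanov-seidel}, arcs joining two of three marked points in a disc give rise to Lagrangian spheres in $M$, and the dimension of their Floer cohomology is twice the geometric intersection number of the arcs. With one arc fixed, that number is unbounded. Since $n \geq 2$, Lagrangian isotopies of spheres are Hamiltonian, and so preserve Floer cohomology in $X$.
\end{proof}

\section{Rigidity\label{sec:rigidity}}

In this section, $a \geq 2$ and the admissible group $\Gamma$ are arbitrary. We take $\Pi$ and $K$ from Lemma \ref{th:admissible}, and $X$ as in \eqref{eq:x}. We need the following form of the Siu-Beauville theorem.

\begin{theorem}[\protect{Napier-Ramachandran \cite{napier-ramachandran}, Catanese \cite{catanese03}}] \label{th:fibration}
Let $Y'$ be a compact K\"ahler manifold, and $\pi_1(Y') \rightarrow \Pi$ a surjection with finitely generated kernel onto the fundamental group of a closed oriented surface of genus $\geq 2$. Then there is a holomorphic map with connected fibres from $Y'$ onto a closed Riemann surface $C'$, which induces that surjection for a suitable identification $\pi_1(C') \iso \Pi$.
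\end{theorem}

The proof of the next result follows the pattern of \cite{catanese00}; see also \cite{llosa} for related arguments about subgroups of products of surface groups.

\begin{proposition} \label{th:map}
Let $X'$ be a compact K\"ahler manifold. Every isomorphism $\pi_1(X') \iso \Gamma$ is induced by a holomorphic or antiholomorphic map $X' \rightarrow X$.
\end{proposition}

\begin{proof}
Let $\tilde{X}'$ be the universal cover, with its action of $\Gamma$, and set $Y' = \tilde{X}'/K$.

{\bf Step 1.} {\em For each $j$, there is a holomorphic or antiholomorphic map $F_j: \tilde{X}' \rightarrow \HH$ such that $F_j(\gamma x) = \gamma_j F_j(x)$ for all $\gamma \in \Gamma$.}

The $j$-th projection $K \rightarrow \Pi$ is onto, by \eqref{eq:pi}. Its kernel is isomorphic to $K_{n-1}$, which is finitely generated by Lemma \ref{th:dps}. Let $g: Y' \rightarrow C'$ be the map provided by Theorem \ref{th:fibration}, and $\tilde{g}: \tilde{X}' \rightarrow \DD$ its lift to universal covers, where $\DD$ is a disc.

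Any $\gamma \in \Gamma$ acts on $Y'$, and normalizes the kernel of $K \rightarrow \Pi$. The restriction of $g \circ \gamma$ to a smooth fibre of $g$ is therefore trivial on fundamental groups. It lifts to $\DD$, and is constant by the maximum principle. So $\gamma$ descends to an automorphism of $C'$. Lifting again, we get a holomorphic action of $\Gamma$ on $\DD$ which makes $\tilde{g}$ equivariant, and in which $K$ acts through the covering group $\Pi$.

The automorphism of $\DD$ associated to $\gamma$ normalizes $\Pi$, and acts on it as conjugation by $\gamma_j$. The centralizer of $\Pi$ is trivial, both in $\mathit{Aut}(\DD)$ and in $\Delta$. Hence, $\gamma$ acts trivially on $\DD$ if and only if $\gamma_j = 1$. By Lemma \ref{th:admissible}, we obtain a faithful action of the whole of $\Delta$ on $\DD$. It is discrete, since $\Pi$ has finite index. Any two faithful discrete orientation-preserving actions of a triangle group on the hyperbolic plane are conjugate by an isometry, which may reverse orientation. Compose $\tilde{g}$ with such an isometry $\DD \rightarrow \HH$ to get $F_j$.

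{\bf Step 2.} {\em The $F_j$ are either all holomorphic or all antiholomorphic.}

By \eqref{eq:equivariance}, $d(\phi \circ F_j)$ descends to a closed one-form $\alpha_j$ on $Y'$, whose period along $\gamma \in K$ is $b(\gamma_j)$. By definition of $K$, $\sum_j [\alpha_j] = 0$. Let $J$ be the set of those $j$ for which $F_j$ is holomorphic. Then
\begin{equation}
\sum_{j \in J} [\alpha_j] = -\sum_{j \notin J} [\alpha_j] \in H^{1,0}(Y') \cap H^{0,1}(Y') = 0.
\end{equation}
Suppose that there are indices $i \in J$ and $j \notin J$. Take $\gamma \in K$ with $b(\gamma_i) = -b(\gamma_j) \neq 0$, and with all other components trivial. The left hand side has nonzero period along $\gamma$, which is a contradiction. After possibly replacing $X'$ by its conjugate, we may therefore assume that $F = (F_0,\dots,F_n)$ is holomorphic.

{\bf Step 3.} {\em $F$ takes values in $\tilde{X}$.}

The holomorphic function $p_n \circ F$ is $K$-invariant. Since $Y'$ is compact, it equals a constant $c$. By Lemma \ref{th:admissible}, there is a $\gamma \in \Gamma$ with $\rho(\gamma) = \zeta$. Then \eqref{eq:rotate} gives $c - 1 = \zeta(c-1)$, so $c = 1$. The $\Gamma$-equivariant map $F: \tilde{X}' \rightarrow \tilde{X}$ descends to the required map.
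\end{proof}

\begin{lemma} \label{th:nodal}
Let $Z$ be a compact connected K\"ahler space of dimension $n$, with at most ordinary double points. Suppose that there is a continuous map $h: X \rightarrow Z$ which is an isomorphism on fundamental groups, and such that $h^*: H^2(Z;\R) \rightarrow H^2(X;\R)$ is injective. Then $Z$ is biholomorphic to $X$ or to its conjugate.
\end{lemma}

\begin{proof}
Let $X' \rightarrow Z$ be the blowup of the double points. This is a K\"ahler manifold. The exceptional divisors are smooth quadrics of dimension $n-1 \geq 1$, hence simply connected, and so $\pi_1(X') = \pi_1(Z)$. Apply Proposition \ref{th:map} to the inverse of $h_*$. After possibly conjugating $Z$, we get a holomorphic map $X' \rightarrow X$. Its restriction to an exceptional divisor lifts to $\tilde{X} \subset \HH^{n+1}$, hence is constant. Since $Z$ is normal, the map descends to a holomorphic $f: Z \rightarrow X$.

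The composition $f \circ h$ induces the identity on $\pi_1(X)$, up to conjugation. The class $[\omega]$ is pulled back from $\HH^{n+1}/\Gamma$, which is a classifying space for $\Gamma$. Therefore $f \circ h$ preserves $[\omega]$, and has degree one. In particular, $f$ has degree one. Moreover, a self-map of degree one is an isomorphism on real cohomology. Since $h^*$ is injective on $H^2$, it follows that $f^*: H^2(X;\R) \rightarrow H^2(Z;\R)$ is onto.

Thus the K\"ahler class of $Z$ is pulled back from $X$, which implies that $f$ has no fibres of positive dimension. A finite map of degree one from an irreducible reduced space onto a manifold is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}\ignorespaces]
\label{th:local}
\end{proof}
\end{document}
```The source above breaks off before the last proof. The complete paper follows and replaces it.

```latex
\documentclass{amsart}
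\usepackage{amssymb,amsfonts,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\iso}{\cong}
\newcommand{\PSL}{\mathit{PSL}}

\begin{document}
\title[Suspended vanishing cycles]{Suspended vanishing cycles, \\ with an application to Donaldson's question}
\maketitle

\section{Introduction}

By a nodal degeneration we mean a proper flat holomorphic map from a K\"ahler space onto a disc, whose fibres $X_t$, $t \neq 0$, are smooth, and whose central fibre $X_0$ is singular with only ordinary double points. Each double point determines a Lagrangian sphere in $X_t$, its vanishing cycle. Donaldson \cite{donaldson} asked whether every Lagrangian sphere in a smooth complex projective variety arises in this way. We show that this fails in each dimension $n \geq 2$, even if one is allowed to move the sphere by a symplectomorphism and to change the complex structure arbitrarily.

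\begin{theorem} \label{th:main}
For every $n \geq 2$ there is a smooth complex projective variety $X$ of dimension $n$, with ample canonical bundle and a K\"ahler form in the canonical class, such that:
\begin{itemize}
\item[(i)] $X$ contains an embedded Lagrangian sphere.
\item[(ii)] Every compact K\"ahler manifold homotopy equivalent to $X$ is biholomorphic to $X$ or to its complex conjugate.
\item[(iii)] No nodal degeneration has smooth fibres homotopy equivalent to $X$.
\end{itemize}
\end{theorem}

The closest earlier result is that of Corti and Smith \cite{corti-smith}. They used Mori theory to find a nullhomologous Lagrangian sphere in a projective threefold which is not a vanishing cycle. For surfaces the question has, to our knowledge, remained open, and the available evidence pointed the other way (see \cite{hind,evans} for some rational surfaces, and \cite{sheridan-smith} for a Floer-theoretic statement about certain $K3$ surfaces).

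The idea comes from Seidel's study of the suspension of a Lefschetz fibration, which adds the square of a new variable to a function $p$. In \cite[Section 6]{seidel}, a vanishing cycle of the suspension is identified with the double of a Lefschetz thimble of $p$, and this is used to compute Fukaya categories. The description as a double involves only one fibre of the suspension, and says exactly where in that fibre the sphere lies. We use it to see that the sphere embeds into a quotient of the fibre, by a group which preserves no other fibre. In the quotient the sphere is still present, but the degeneration is lost. Two further ingredients are borrowed. A finite cover of $X$ is a variety of the kind introduced by Dimca, Papadima and Suciu \cite{dps}. The use of triangle groups to obtain a rigid quotient follows Beauville's surfaces, as analyzed by Catanese \cite{catanese00}.

The sphere in (i) can be replaced by the Milnor fibre of any isolated hypersurface singularity (Theorem \ref{th:milnor}), so $X$ can be made to contain infinitely many non-isotopic Lagrangian spheres. All these varieties have infinite fundamental group. We also give a simply connected surface for which the answer to Donaldson's question is negative (Proposition \ref{th:quadric}), but that surface does not have properties (ii) and (iii).

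\section{Suspension\label{sec:suspension}}

Let $P$ be a K\"ahler manifold of complex dimension $n$, and $p: P \rightarrow \C$ a holomorphic function having $1$ as a regular value. A {\em thimble} for $p$ is a Lagrangian submanifold $U \subset P$, parametrized by the closed unit ball $\{|t| \leq 1\} \subset \R^n$ in such a way that
\begin{equation}
p|U = |t|^2.
\end{equation}
Its boundary $V = \partial U$ is a Lagrangian sphere in $p^{-1}(1)$. This agrees with the usual terminology: the centre of $U$ is a nondegenerate critical point, and $V$ is its vanishing cycle along the path $[0,1]$.

Take another such datum in dimension one, consisting of a Riemann surface $\Sigma$ with an area form, a function $\phi$, and a thimble $I \iso [-1,1]$. Define the suspension by
\begin{equation}
\begin{aligned}
& p^\sigma(x,y) = p(x) + \phi(y): P \times \Sigma \longrightarrow \C, \\
& U^\sigma = \{(x,y) \in U \times I \;:\; p^\sigma(x,y) \leq 1\}.
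\end{aligned}
\end{equation}
Up to a sign, the construction from \cite{seidel} is the case $\Sigma = \C$, $\phi(y) = y^2$. The product $U \times I$ is Lagrangian, and if $s$ is the parameter on $I$, the restriction of $p^\sigma$ to it equals $|t|^2 + s^2$. This proves:

\begin{lemma} \label{th:double}
Suppose that $1$ is a regular value of $p^\sigma$. Then $U^\sigma$ is a thimble for $p^\sigma$. Its boundary $V^\sigma$ lies in $U \times I$, and projection to $P$ exhibits $V^\sigma$ as two copies of $U$ glued along $V$. \qed
\end{lemma}

\section{A double cover\label{sec:quadric}}

The following example shows, in a simple situation, how a symmetry restricts the possible vanishing cycles. Nothing later depends on it.

Let $Q \subset \C P^3$ be a smooth quadric, and $W \rightarrow Q$ the double cover branched along a smooth curve in $|\mathcal{O}(6)|$, with covering involution $\iota$. The surface $W$ is simply connected. Its canonical bundle is the pullback of $\mathcal{O}(1)$, and $K^2 = p_g = 4$. Equip $W$ with a K\"ahler form in the canonical class. Call $\delta \in H_2(W;\Z)$ a {\em vanishing class} if it is obtained from a vanishing cycle of some nodal degeneration by transport through smooth families, where all the surfaces involved, including the nodal one, have ample canonical bundle. Every vanishing class is represented by a Lagrangian sphere.

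The ampleness condition excludes no vanishing cycles. Indeed, in the families used for symplectic parallel transport the K\"ahler class is locally constant, so it stays equal to the canonical class on smooth fibres. The same then holds on a nodal fibre, whose second cohomology injects into that of a nearby fibre.

\begin{proposition} \label{th:quadric}
$W$ contains a Lagrangian sphere whose homology class is not a vanishing class.
\end{proposition}

\begin{proof}
By \cite{horikawa}, the canonical system of a minimal surface of general type with $K^2 = p_g = 4$ is base point free, and defines a map of degree two onto a quadric. For each of the families above, the relative canonical map is therefore finite of degree two. Since the total space is normal, $\iota$ extends to a fibrewise involution of it. That involution either fixes a given node or takes it to another node. Hence, every vanishing class satisfies
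\begin{equation} \label{eq:constraint}
\delta \cdot \iota\delta \in \{-2,0,2\}.
\end{equation}

Let $\VV$ be the set of vanishing classes obtained by keeping $Q$ fixed and letting the branch curve acquire a node. Locally, the corresponding spheres are suspensions, and $\iota$ exchanges their two halves. So $\VV$ lies in the $(-1)$-eigenspace $H^- \subset H_2(W;\R)$. Let $G$ be the monodromy group on $H^-$ of the family $\{z^2 = f(x)\}$, where $f \in H^0(Q,\mathcal{O}(6))$ lies outside the discriminant. It is generated by the reflections in $\VV$, and acts transitively on $\VV$ because the discriminant is irreducible.

If one allows all $f$, the total space of this family is an affine bundle over the total space of $\mathcal{O}_Q(3)$, so it is smooth and homotopy equivalent to $Q$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{deligne}, monodromy invariant cohomology classes are pulled back from $Q$. Thus no nonzero element of $H^-$ is orthogonal to $\VV$, and $\VV$ spans $H^-$. It follows that $H^-$ is irreducible, since a nonzero invariant subspace must contain an element of $\VV$. The intersection form on $H^-$ is indefinite: it is negative on $\VV$, and positive on the duals of real parts of holomorphic two-forms. An irreducible real representation of a finite group has no indefinite invariant symmetric form, so $G$ is infinite. By irreducibility, every nonzero vector has an infinite orbit.

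Now degenerate $Q$ to a cone whose vertex is not on the branch curve. The double cover acquires two nodes exchanged by $\iota$, which gives a Lagrangian sphere $S \subset W$ with $[S] \cdot \iota[S] = 0$. The integral class $[S] - \iota[S] \in H^-$ is nonzero, so its orbit is unbounded, and therefore its intersection numbers with elements of $\VV$ are unbounded. Choose a Lagrangian sphere $V$ with $[V] \in \VV$, such that $k = [V] \cdot [S] = -[V] \cdot \iota[S]$ satisfies $|k| \geq 2$. Let $L$ be the image of $V$ under the Dehn twist along $S$. Then
\begin{equation}
[L] \cdot \iota[L] = ([V] + k[S]) \cdot (-[V] + k\,\iota[S]) = 2 - 2k^2 \leq -6,
\end{equation}
which violates \eqref{eq:constraint}.
\end{proof}

Here $L$ is still the image of a vanishing cycle under a symplectomorphism. To rule that out as well, we need a much larger symmetry group.

\section{Triangle maps\label{sec:triangle}}

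Set $\zeta = e^{2\pi i/3}$ and $\Lambda = (1-\zeta)\Z[\zeta] \subset \C$. Note that $1 \notin \Lambda$. Let $\Theta$ be the solvable group of transformations $z \mapsto \rho z + b$ with $\rho^3 = 1$ and $b \in \Lambda$. It is the orientation-preserving part of the group generated by reflections in the sides of the equilateral triangle with vertices $0$, $1$, $1+\zeta$.

Fix an integer $a \geq 2$; for Theorem \ref{th:main}, $a = 2$ is enough. In the hyperbolic plane $\HH$, take a triangle $T$ with counterclockwise vertices $o,o',o''$ and angles $\pi/(3a)$, $\pi/3$, $\pi/3$. Let $\Delta$ be the orientation-preserving part of its reflection group. Map $T$ conformally onto the equilateral triangle, sending $o,o',o''$ to $0,1,1+\zeta$. By Schwarz reflection, this extends to a holomorphic function $\phi: \HH \rightarrow \C$ satisfying
\begin{equation} \label{eq:equivariance}
\phi(\gamma x) = \rho(\gamma)\phi(x) + b(\gamma), \quad \gamma \in \Delta,
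\end{equation}
where $(\rho,b): \Delta \rightarrow \Theta$ is a surjective homomorphism. The critical points of $\phi$ form the orbit $\Delta o$. Near each of them, $\phi = \lambda + u^a$ for some local coordinate $u$ and some $\lambda \in \Lambda$. Consider
\begin{equation}
p_n(x_0,\dots,x_n) = \phi(x_0) + \cdots + \phi(x_n): \HH^{n+1} \longrightarrow \C.
\end{equation}
All critical values of $p_n$ lie in $\Lambda$, so $\tilde{X}_n = p_n^{-1}(1)$ is a complex manifold of dimension $n$. We give it the K\"ahler form $\omega$ obtained by restricting the sum of the hyperbolic area forms, divided by $2\pi$.

Suppose for the moment that $a = 2$. The half-turn $r$ about $o$ belongs to $\Delta$, and has trivial image in $\Theta$. Let $I$ be the geodesic segment $[o,o'] \cup r[o,o']$. On it, $\phi$ is real, has a nondegenerate minimum at $o$ and no other critical point, and equals $1$ at both ends. So $I$ is a thimble for $\phi$, with parameter $t = \pm\sqrt{\phi}$, and $p_n$ is the $n$-fold suspension of $p_0 = \phi$. Lemma \ref{th:double} yields a Lagrangian sphere
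\begin{equation} \label{eq:sphere}
V_n = \{x \in I^{n+1} \;:\; t_0^2 + \cdots + t_n^2 = 1\} \subset \tilde{X}_n.
\end{equation}

\begin{lemma} \label{th:segment}
Let $a = 2$, and suppose that $\gamma \in \Delta$ takes $x \in I$ to a point of $I$. If $x$ is not an endpoint of $I$, or if $\rho(\gamma) = 1$, then $\gamma$ fixes $o$, and in particular has finite order.
\end{lemma}

\begin{proof}
Multiplying $\gamma$ by $r$ on either side affects neither the assumptions nor the conclusion. We may therefore suppose that $x$ and $\gamma x$ lie on $[o,o']$. Distinct points of $T$ lie in distinct orbits, so $\gamma x = x$. If $x = o$, there is nothing to prove. Interior points of $[o,o']$ have trivial stabilizer in $\Delta$. Finally, $\rho$ is injective on the stabilizer of $o'$.
\end{proof}

Let $a$ be arbitrary again. Suppose that $\Pi \subset \Delta$ is a torsion-free subgroup of finite index, such that
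\begin{equation} \label{eq:pi}
\rho(\Pi) = 1, \quad b(\Pi) = \Lambda.
\end{equation}
Define
\begin{equation}
K_n = \{\gamma \in \Pi^{n+1} \;:\; b(\gamma_0) + \cdots + b(\gamma_n) = 0\}, \quad Y_n = \tilde{X}_n/K_n.
\end{equation}
The next statement is essentially contained in \cite{dps}, and we recall the argument.

\begin{lemma} \label{th:dps}
For $n \geq 1$, $Y_n$ is a connected smooth projective variety whose canonical class is represented by $\omega$, and $K_n$ is finitely generated. For $n \geq 2$, $\tilde{X}_n$ is connected and simply connected.
\end{lemma}

\begin{proof}
Write $C = \HH/\Pi$ and $E = \C/\Lambda$. By \eqref{eq:equivariance}, $p_n$ descends to a map
\begin{equation} \label{eq:compact}
\bar{p}_n: C^{n+1} \longrightarrow E.
\end{equation}
The group $\Pi^{n+1}$ permutes the level sets $p_n^{-1}(1+\lambda)$, $\lambda \in \Lambda$, transitively, with stabilizer $K_n$. Hence $Y_n$ is a regular fibre of \eqref{eq:compact}. Its normal bundle is trivial, so its canonical bundle is the restriction of that of $C^{n+1}$.

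We have $\HH^{n+1}/K_n = C^{n+1} \times_E \C$. On this space, $p_n$ is a proper holomorphic function with isolated critical points. By Picard-Lefschetz theory, applied over an exhausting sequence of discs, the space is obtained up to homotopy by attaching $(n+1)$-cells to the regular fibre $Y_n$. Therefore $Y_n$ is connected, and $\pi_1(Y_n) \rightarrow K_n$ is onto for $n \geq 1$ and an isomorphism for $n \geq 2$.
\end{proof}

From now on we fix $n \geq 2$, and usually omit it from the notation.

\section{Free quotients\label{sec:quotients}}

Let $\Gamma_0 \subset \Delta^{n+1}$ be the subgroup of those $\gamma$ for which
\begin{equation} \label{eq:gamma0}
\rho(\gamma_0) = \cdots = \rho(\gamma_n), \quad b(\gamma_0) + \cdots + b(\gamma_n) = 1 - \rho(\gamma_0).
\end{equation}
Writing $\rho(\gamma)$ for the common value of the $\rho(\gamma_j)$, we have
\begin{equation} \label{eq:rotate}
p_n(\gamma x) - 1 = \rho(\gamma)\,(p_n(x) - 1).
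\end{equation}
So $\Gamma_0$ preserves $\tilde{X}$, and rotates the other fibres around it. We are looking for a subgroup which acts freely, but still surjects onto each factor $\Delta$.

A {\em matching condition} consists of two indices $i \neq j$, a nonabelian finite simple group $H$, and two surjections $\theta,\theta': \Delta \rightarrow H$. An element $\gamma \in \Delta^{n+1}$ satisfies it if $\theta(\gamma_i) = \theta'(\gamma_j)$.

\begin{theorem}[\protect{Garion-Penegini \cite{garion-penegini}}] \label{th:beauville}
For all sufficiently large $d$, there are two surjections $\theta,\theta'$ from $\Delta$ to the alternating group of degree $d$, with the following property. If $\gamma,\gamma' \in \Delta$ have finite order and $\theta(\gamma) = \theta'(\gamma')$, then $\gamma = \gamma' = 1$.
\end{theorem}

In its original form, this says that for any two hyperbolic types, almost all alternating groups admit an unmixed Beauville structure of those types. We have taken both types to be $(3a,3,3)$, and used the fact that every element of finite order in $\Delta$ is conjugate to a rotation about a vertex of $T$.

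Call $\Gamma \subset \Gamma_0$ {\em admissible} if it is the subgroup defined by a finite list of matching conditions, such that the groups $H$ in the list are pairwise non-isomorphic, and such that for each pair $i<j$ the list contains a condition as in Theorem \ref{th:beauville}. Admissible subgroups exist, since we can use a different $d$ for each pair. By construction,
\begin{equation} \label{eq:two}
\parbox{28em}{if two of the components of $\gamma \in \Gamma$ have finite order, then both of them are trivial.}
\end{equation}

\begin{lemma} \label{th:admissible}
Let $\Gamma$ be admissible. Then $\Gamma$ acts freely on $\HH^{n+1}$, and each projection $\Gamma \rightarrow \Delta$ is onto. Moreover, there is a torsion-free normal subgroup $\Pi \subset \Delta$ of finite index, satisfying \eqref{eq:pi}, such that $\Gamma \cap \Pi^{n+1} = K_n$.
\end{lemma}

\begin{proof}
If $\gamma$ has a fixed point, all its components have finite order, so $\gamma = 1$ by \eqref{eq:two}.

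Let $N \subset \Delta$ be the intersection of the kernels of all the $\theta$ and $\theta'$ in the list. It is normal, of finite index, and torsion-free. The quotient $\Delta/N$ is a subdirect product of nonabelian simple groups, hence a product of such groups, and in particular perfect. The quotient of $\Theta$ by the image of $N$ is then both perfect and solvable. Therefore, $N \rightarrow \Theta$ is onto. It follows that $\Pi = N \cap \ker(\rho)$ satisfies \eqref{eq:pi}. Elements of $\Pi^{n+1}$ satisfy all the matching conditions, so $\Gamma \cap \Pi^{n+1} = K_n$.

For a fixed index $i$, consider the homomorphism
\begin{equation} \label{eq:independent}
\Delta \longrightarrow \Theta \times \textstyle\prod H,
\end{equation}
where the product is over the conditions involving $i$, and we use whichever of $\theta,\theta'$ is applied to the $i$-th component. It surjects onto $\prod H$ because the factors are simple and pairwise non-isomorphic. Since $N \rightarrow \Theta$ is onto, \eqref{eq:independent} is itself surjective. Now suppose that one component $\gamma_j$ is given. Choose elements of $\Theta$ for the other indices so that \eqref{eq:gamma0} holds. Also choose an element of $H$ for each condition, taking it to be the image of $\gamma_j$ if the condition involves $j$. By surjectivity of \eqref{eq:independent}, there are $\gamma_i$, $i \neq j$, with these prescribed images. Together with $\gamma_j$, they form an element of $\Gamma$.
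\end{proof}

In particular, $K = K_n$ is a normal subgroup of finite index in $\Gamma$, and
\begin{equation} \label{eq:x}
X = \tilde{X}/\Gamma
\end{equation}
is a free finite quotient of $Y$. By Lemma \ref{th:dps}, it is a smooth projective variety with $\pi_1(X) = \Gamma$, and its canonical class is represented by the K\"ahler form $\omega$.

\begin{proposition} \label{th:embeds}
Let $a = 2$, and let $\Gamma$ be admissible. Then the Lagrangian sphere \eqref{eq:sphere} embeds into $X$.
\end{proposition}

\begin{proof}
Suppose that $x$ and $\gamma x$ both lie on $V_n$, for some $\gamma \in \Gamma$. Then $x_j$ and $\gamma_jx_j$ lie in $I$ for all $j$. Since $\sum_j t_j^2 = 1$, at most one of the $x_j$ is an endpoint of $I$. By Lemma \ref{th:segment}, at least $n \geq 2$ components of $\gamma$ have finite order, and by \eqref{eq:two} these are trivial. Hence $\rho(\gamma) = 1$. Lemma \ref{th:segment} now shows that every component has finite order, so $\gamma = 1$.
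\end{proof}

\section{Milnor fibres\label{sec:milnor}}

By imposing more matching conditions, one can embed larger parts of $\tilde{X}$. We need a standard fact about Fuchsian groups (compare \cite{long-reid}).

\begin{lemma} \label{th:residual}
For any $1 \neq \gamma \in \Delta$, there are arbitrarily large primes $\ell$ and surjections $\theta: \Delta \rightarrow \PSL_2(\F_\ell)$ with $\theta(\gamma) \neq 1$.
\end{lemma}

\begin{proof}
After conjugation, $\Delta$ is generated by finitely many matrices of determinant one with entries in a number field. For all but finitely many primes $\ell$ which split completely in that field, reduction gives a homomorphism to $\PSL_2(\F_\ell)$. Any given nontrivial element survives for large $\ell$. Since $\Delta$ is infinite and not solvable, the image for large $\ell$ has more than $60$ elements and is not metabelian. By Dickson's classification, no proper subgroup has these properties.
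\end{proof}

\begin{lemma} \label{th:compact}
For every compact $B \subset \tilde{X}$, there is an admissible $\Gamma$ such that $B$ injects into $\tilde{X}/\Gamma$.
\end{lemma}

\begin{proof}
Start with any admissible group. Only finitely many of its elements $\gamma \neq 1$ satisfy $\gamma B \cap B \neq \emptyset$, and we remove them one at a time. Choose $i$ with $\gamma_i \neq 1$, and any $j \neq i$. Apply Lemma \ref{th:residual} to $\gamma_i$, with $\PSL_2(\F_\ell)$ larger than all the simple groups used so far. Since $\theta(\gamma_i)$ is not central, we can compose $\theta$ with an inner automorphism to get $\theta'$ such that $\theta'(\gamma_j) \neq \theta(\gamma_i)$. Add this matching condition to the list.
\end{proof}

Let $q$ be a polynomial in $n+1$ variables with $q(0) = 0$, which has an isolated critical point at the origin, of Milnor number $\mu$. Its Milnor fibre $M$ is a simply connected Liouville domain, well-defined up to deformation. Floer cohomology will be taken with $\Z/2$ coefficients.

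\begin{theorem} \label{th:milnor}
Let $a \geq \mu+2$. There is an admissible $\Gamma$ such that $X$ contains a symplectically embedded Milnor fibre $M$ of $q$. For Lagrangian spheres in the interior of $M$, Floer cohomology in $X$ agrees with that in $M$.
\end{theorem}

\begin{proof}
Take any $\Pi$ as in Lemma \ref{th:admissible}. Near one of its critical points, \eqref{eq:compact} has the form $u_0^a + \cdots + u_n^a$. Let $\beta$ be a cutoff function supported in that chart and equal to $1$ near the origin. For small $s \in \C$, consider $\bar{p}_n + s\beta q$. Where this fails to be holomorphic, it is $C^1$-close to a holomorphic submersion. Hence its regular fibres are symplectic, and its critical points lie in the region where it is holomorphic. The pairs $(s,z)$ such that $z$ is a critical value form a proper analytic subset, whose complement is connected. By parallel transport, all regular fibres are symplectomorphic to $Y$. For $s \neq 0$, the critical point at the origin is equivalent to that of $sq$, which is $(\mu+1)$-determined. So $Y$ contains a Milnor fibre $M$ of $q$. Since $M$ is simply connected, it lifts to $\tilde{M} \subset \tilde{X}$. Apply Lemma \ref{th:compact} to $\tilde{M}$.

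The form $\omega$ is exact on $\tilde{X}$. In particular, $X$ contains no nonconstant pseudo-holomorphic spheres, or discs with boundary on a Lagrangian sphere. Because $H^1(M;\R) = 0$, there is a primitive of $\omega$ on $\tilde{X}$ which restricts to the Liouville form on $\tilde{M}$. Take two transverse Lagrangian spheres in $M$, and use almost complex structures on $X$ which are of contact type along $\partial M$. The boundary of a Floer strip is a loop in $M$, so the strip has a lift to $\tilde{X}$ whose boundary lies in $\tilde{M}$. By the integrated maximum principle \cite[Lemma 7.2]{abouzaid-seidel}, the entire lift lies in $\tilde{M}$. The two Floer complexes are therefore the same.
\end{proof}

\begin{corollary}
One can choose $a$ and an admissible $\Gamma$ so that $X$ contains infinitely many Lagrangian spheres, no two of which are Lagrangian isotopic.
\end{corollary}

\begin{proof}
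Take $q = u_0^3 + u_1^2 + \cdots + u_n^2$. By \cite{khovanov-seidel}, arcs joining two of three marked points in a disc give rise to Lagrangian spheres in $M$, and the dimension of their Floer cohomology is twice the geometric intersection number of the arcs. With one arc fixed, that number is unbounded. Since $n \geq 2$, Lagrangian isotopies of spheres are Hamiltonian, and so preserve Floer cohomology in $X$.
\end{proof}

\section{Rigidity\label{sec:rigidity}}

In this section, $a \geq 2$ and the admissible group $\Gamma$ are arbitrary. We take $\Pi$ and $K$ from Lemma \ref{th:admissible}, and $X$ as in \eqref{eq:x}. We need the following form of the Siu-Beauville theorem.

\begin{theorem}[\protect{Napier-Ramachandran \cite{napier-ramachandran}, Catanese \cite{catanese03}}] \label{th:fibration}
Let $Y'$ be a compact K\"ahler manifold, and $\pi_1(Y') \rightarrow \Pi$ a surjection with finitely generated kernel onto the fundamental group of a closed oriented surface of genus $\geq 2$. Then there is a holomorphic map with connected fibres from $Y'$ onto a closed Riemann surface $C'$, which induces that surjection for a suitable identification $\pi_1(C') \iso \Pi$.
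\end{theorem}

The proof of the next result follows the pattern of \cite{catanese00}; see also \cite{llosa} for related arguments about subgroups of products of surface groups.

\begin{proposition} \label{th:map}
Let $X'$ be a compact K\"ahler manifold. Every isomorphism $\pi_1(X') \iso \Gamma$ is induced by a holomorphic or antiholomorphic map $X' \rightarrow X$.
\end{proposition}

\begin{proof}
Let $\tilde{X}'$ be the universal cover, with its action of $\Gamma$, and set $Y' = \tilde{X}'/K$.

{\bf Step 1.} {\em For each $j$, there is a holomorphic or antiholomorphic map $F_j: \tilde{X}' \rightarrow \HH$ such that $F_j(\gamma x) = \gamma_j F_j(x)$ for all $\gamma \in \Gamma$.}

The $j$-th projection $K \rightarrow \Pi$ is onto, by \eqref{eq:pi}. Its kernel is isomorphic to $K_{n-1}$, which is finitely generated by Lemma \ref{th:dps}. Let $g: Y' \rightarrow C'$ be the map provided by Theorem \ref{th:fibration}, and $\tilde{g}: \tilde{X}' \rightarrow \DD$ its lift to universal covers, where $\DD$ is a disc.

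Any $\gamma \in \Gamma$ acts on $Y'$, and normalizes the kernel of $K \rightarrow \Pi$. The restriction of $g \circ \gamma$ to a smooth fibre of $g$ is therefore trivial on fundamental groups. It lifts to $\DD$, and is constant by the maximum principle. So $\gamma$ descends to an automorphism of $C'$. Lifting again, we get a holomorphic action of $\Gamma$ on $\DD$ which makes $\tilde{g}$ equivariant, and in which $K$ acts through the covering group $\Pi$.

The automorphism of $\DD$ associated to $\gamma$ normalizes $\Pi$, and acts on it as conjugation by $\gamma_j$. The centralizer of $\Pi$ is trivial, both in $\mathit{Aut}(\DD)$ and in $\Delta$. Hence, $\gamma$ acts trivially on $\DD$ if and only if $\gamma_j = 1$. By Lemma \ref{th:admissible}, we obtain a faithful action of the whole of $\Delta$ on $\DD$. It is discrete, since $\Pi$ has finite index. Any two faithful discrete orientation-preserving actions of a triangle group on the hyperbolic plane are conjugate by an isometry, which may reverse orientation. Compose $\tilde{g}$ with such an isometry $\DD \rightarrow \HH$ to get $F_j$.

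{\bf Step 2.} {\em The $F_j$ are either all holomorphic or all antiholomorphic.}

By \eqref{eq:equivariance}, $d(\phi \circ F_j)$ descends to a closed one-form $\alpha_j$ on $Y'$, whose period along $\gamma \in K$ is $b(\gamma_j)$. By definition of $K$, $\sum_j [\alpha_j] = 0$. Let $J$ be the set of those $j$ for which $F_j$ is holomorphic. Then
\begin{equation}
\sum_{j \in J} [\alpha_j] = -\sum_{j \notin J} [\alpha_j] \in H^{1,0}(Y') \cap H^{0,1}(Y') = 0.
\end{equation}
Suppose that there are indices $i \in J$ and $j \notin J$. Take $\gamma \in K$ with $b(\gamma_i) = -b(\gamma_j) \neq 0$, and with all other components trivial. The left hand side has nonzero period along $\gamma$, which is a contradiction. After possibly replacing $X'$ by its conjugate, we may therefore assume that $F = (F_0,\dots,F_n)$ is holomorphic.

{\bf Step 3.} {\em $F$ takes values in $\tilde{X}$.}

The holomorphic function $p_n \circ F$ is $K$-invariant. Since $Y'$ is compact, it equals a constant $c$. By Lemma \ref{th:admissible}, there is a $\gamma \in \Gamma$ with $\rho(\gamma) = \zeta$. Then \eqref{eq:rotate} gives $c - 1 = \zeta(c-1)$, so $c = 1$. The $\Gamma$-equivariant map $F: \tilde{X}' \rightarrow \tilde{X}$ descends to the required map.
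\end{proof}

\begin{lemma} \label{th:nodal}
Let $Z$ be a compact connected K\"ahler space of dimension $n$, with at most ordinary double points. Suppose that there is a continuous map $h: X \rightarrow Z$ which is an isomorphism on fundamental groups, and such that $h^*: H^2(Z;\R) \rightarrow H^2(X;\R)$ is injective. Then $Z$ is biholomorphic to $X$ or to its conjugate.
\end{lemma}

\begin{proof}
Let $X' \rightarrow Z$ be the blowup of the double points. This is a K\"ahler manifold. The exceptional divisors are smooth quadrics of dimension $n-1 \geq 1$, hence simply connected, and so $\pi_1(X') = \pi_1(Z)$. Apply Proposition \ref{th:map} to the inverse of $h_*$. After possibly conjugating $Z$, we get a holomorphic map $X' \rightarrow X$. Its restriction to an exceptional divisor lifts to $\tilde{X} \subset \HH^{n+1}$, hence is constant. Since $Z$ is normal, the map descends to a holomorphic $f: Z \rightarrow X$.

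The composition $f \circ h$ induces the identity on $\pi_1(X)$, up to conjugation. The class $[\omega]$ is pulled back from $\HH^{n+1}/\Gamma$, which is a classifying space for $\Gamma$. Therefore $f \circ h$ preserves $[\omega]$, and has degree one. In particular, $f$ has degree one. Moreover, a self-map of degree one is an isomorphism on real cohomology. Since $h^*$ is injective on $H^2$, it follows that $f^*: H^2(X;\R) \rightarrow H^2(Z;\R)$ is onto.

Thus the K\"ahler class of $Z$ is pulled back from $X$, which implies that $f$ has no fibres of positive dimension. A finite map of degree one from an irreducible reduced space onto a manifold is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $a = 2$, any admissible $\Gamma$, and $X = \tilde{X}/\Gamma$. Part (i) is Proposition \ref{th:embeds}. Part (ii) is Lemma \ref{th:nodal}, applied to a homotopy equivalence.

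For (iii), suppose that there is a nodal degeneration whose smooth fibre $X_t$ is homotopy equivalent to $X$. Up to homotopy, $X_0$ is obtained from $X_t$ by attaching an $(n+1)$-cell along each vanishing cycle. Since $n+1 \geq 3$, the composition $X \simeq X_t \rightarrow X_0$ is an isomorphism on fundamental groups and injective on $H^2$. By Lemma \ref{th:nodal}, $X_0$ is smooth, which is a contradiction.
\end{proof}

\begin{remark}
The proofs of {\rm (ii)} and {\rm (iii)} apply to all $a$ and all admissible $\Gamma$, and hence to the varieties from Theorem \ref{th:milnor}. For $n = 2$, the K\"ahler assumption in {\rm (ii)} is unnecessary, since a compact complex surface with even first Betti number is K\"ahler.
\end{remark}

\end{document}
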